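# Additive higher Chow groups of fields of characteristic zero and the additive dilogarithm

Claude

*Autonomous unpublished manuscript*

**Abstract.** Park described Cathelineau's four-term dilogarithm sequence by algebraic cycles, assuming that the field is algebraically closed and that a certain regulator is an isomorphism. We show that the regulator assumption is false, and prove a corrected, unconditional theorem over every field of characteristic zero. This follows from a computation in all degrees, codimensions and moduli. The simplicial additive Chow groups are the relative K-groups of truncated polynomial rings, plus one explicit summand. The standard cubical additive Chow groups vanish outside the Milnor range.

## 1. Introduction

Let $k$ be a field of characteristic $0$, and let $m\ge2$ and $q\ge1$. Put $k_m=k[x]/(x^m)$, $U=\operatorname{Spec}k[x^{\pm1}]$ and $\Omega^i_k=\Omega^i_{k/\mathbb Z}$, with $\Omega_k^i=0$ for $i<0$.

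Let $P^n$ denote either

- the cube $\square^n=\mathbb A^n\subset(\mathbb P^1)^n$, with faces $y_i\in\{0,1\}$, or
- the simplex $\Delta^n=\{y_0+\dots+y_n=1\}\subset\mathbb P^n$, with faces $y_i=0$.

Let $\overline P^n$ be the indicated compactification and $H$ its reduced divisor at infinity. A locally closed subset of $U\times P^n$ is *good* if it meets $U\times F$ in codimension $\ge q$ for every face $F$, including $P^n$. An integral closed subscheme has *modulus $m$* if $H\ge m\{x=0\}$ on the normalization of its closure in $\mathbb A^1\times\overline P^n$.

The good cycles of codimension $q$ and modulus $m$, modulo degenerate cycles, form a complex $C^q$. We write its $n$-th homology as
$$CH^q_\square(m,n)\qquad\text{or}\qquad CH^q_\Delta(m,n).$$
The first is the standard additive higher Chow group $CH^q(\mathbb A^1_k|m\{0\},n)=TCH^q(k,n+1;m-1)$ of [R, BS, KP2], defined by the "sum" modulus condition. The second is its simplicial analogue, in the spirit of [BE1].

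An element $\alpha\in k^\times$ acts by pull-back along $x\mapsto\alpha x$, written $\alpha*$. For a $k$-vector space $V$, we write $V\{w\}$ for $V$ with $\alpha*v=\alpha^wv$, and call $w$ the *weight*.

### Previous results

For zero-cycles, that is in the *Milnor range* $q=n+1$, Bloch–Esnault [BE2] and Rülling [R] proved that $CH_\square^{n+1}(m,n)\cong\mathbb W_{m-1}\Omega^n_k$. Gupta–Krishna [GK] identified these groups, as a pro-system in $m$, with relative K-groups. Codimension one is treated in [BS].

For one-cycles, Park [P1] used the cubical complex with a "sup" modulus condition. He constructed a regulator $R_2$ on the group $ACH_1(k,2)$, which is the case $q=n=m=2$. Krishna–Levine [KL, §7] proved further non-vanishing results and recorded the conjecture that such regulators are isomorphisms. Krishna–Park [KP1] gave a version for the "strong sup" condition.

Let $\beta(k)$ be the $k$-vector space generated by symbols $\langle a\rangle$, $a\neq0,1$, subject to
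$$\langle a\rangle-\langle b\rangle+a\langle b/a\rangle+(1-a)\langle(1-b)/(1-a)\rangle=0.$$
The main theorem of [P2] realizes Cathelineau's sequence
$$0\to k\to k\oplus\beta(k)\to k\otimes k^\times\to\Omega^1_k\to0\tag{1}$$
by cycles, **assuming** that $k=\bar k$ and that $R_2:ACH_1(k,2)\to k$ is an isomorphism. Unconditional versions were known in terms of K-theory and Bloch groups [BE2, Ü]. To my knowledge, no additive Chow group of $k$ with $2\le q\le n$ had been determined.

### New results

**Theorem A.** $CH^q_\square(m,n)=0$ whenever $q\ne n+1$.

Together with Rülling's theorem, this determines all the standard additive higher Chow groups of $k$. For $k=\mathbb Q$ only $CH^1_\square(m,0)$ is nonzero, whereas $K_i(k_m,(x))\neq0$ for every odd $i>0$. So the spectral sequence to relative K-theory expected in [KP1, (1.1)] does not exist for the sum condition. The simplicial groups do recover K-theory.

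**Theorem B.** Let $j=n+1-q\ge0$ be the dimension of the cycles. With integral coefficients,
$$CH^q_\Delta(m,n)\cong\bigoplus_{\substack{jm\le w<(j+1)m\\ w>0}}\Omega_k^{\,n-2j}\{w\}.$$
The summands with $w\neq jm$ form the Adams eigenspace $K_{n+1}(k_m,(x))^{(q)}$.

**Theorem C.**

1. For every $k$, Park's $R_2$ does not induce an isomorphism $ACH_1(k,2)\to k$, under either the sup or the strong sup condition.
2. Explicit residue maps $\rho_w$ give an isomorphism $CH^2_\Delta(m,2)\cong\bigoplus_{m\le w<2m}k\{w\}$. For $m=2$, triangulating the square turns $R_2$ into $\rho_3$.
3. The simplicial analogue $\mathcal T(k)$ of Park's group of one-cycles, defined in §7, fits into an exact sequence
$$0\to CH^2_\Delta(2,2)\to\mathcal T(k)\to k\otimes k^\times\to CH^2_\Delta(2,1)\to0,$$
and $\mathcal T(k)\cong k\{2\}\oplus k\{3\}\oplus\beta(k)\{1\}$. The part of this sequence on which $(-1)*$ acts by $-1$ is (1). That part of $\mathcal T(k)$ is generated over $\mathbb Z[k^\times]$ by the conics
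$$C_a:\quad(y_0,y_1,y_2)=\frac1{x^2}\left(\frac1a,\ -\frac{(1-ax)^2}{a(1-a)},\ \frac{(1-x)^2}{1-a}\right),\qquad a\ne0,1.$$
For $a\neq b$ they satisfy $C_a-C_b+a*C_{b/a}+(1-a)*C_{(1-b)/(1-a)}=0$ in $\mathcal T(k)$.

We do not compute the cubical sup and strong sup groups themselves.

The main new tool is a localization theorem that preserves the exact modulus (§3). The idea of subdividing by monomial maps and translating by a general point of a torus is due to Bloch [Bl] and Levine [L1]. We confine the subdivision to an $x$-adically thin collar, and replace their blow-ups by a Gröbner degeneration and acyclic carriers.

### Conventions

Cubical objects carry the connections $(y,y')\mapsto yy'$. We write $|-|$ for the homotopy colimit of a simplicial or cubical object. Both indexing categories are sifted (for cubes, see [Ma]), so $|-|$ commutes with finite products of spaces.

On abelian groups, $|-|$ is computed by the complex modulo degeneracies. It is also computed by the normalized complex of elements with all faces but one zero (for cubes, see [L4, Lemma 1.6]). In particular, every homology class has a representative all of whose faces vanish.

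A tilde denotes the reduced part of a functor on augmented $k$-algebras.

## 2. The modulus condition as a localization

Let $\mu$ run through $y_0,\dots,y_n$ in the simplicial case, and through all squarefree monomials in $y_1,\dots,y_n$ in the cubical case. Put
$$A_n=k[x,\ x^m\mu]\subset\mathcal O(U\times P^n).$$
This ring is graded by the exponent of $x$. Its weight $w$ part is $x^w$ times the polynomials of degree $\le\lfloor w/m\rfloor$. Here degree means total degree for simplices, and degree in each variable for cubes.

Let $\mathcal O_n$ be the local ring of $A_n$ at the *vertex*, the ideal of positive weights. Put
$$R_n=\operatorname{Spec}\mathcal O_n[1/x]\subset U\times P^n.$$
These objects are functorial for the structure maps of $P^\bullet$.

**Lemma 1.** An integral closed $Z\subset U\times P^n$ has modulus $m$ if and only if $Z\cap R_n=\emptyset$.

*Proof.* An inequality of Cartier divisors on a normal variety can be tested on valuations. So the modulus condition says that $\max_\mu|x^m\mu|\ge1$ for every valuation of $k(Z)/k$ with $|x|\le1$. Since $\max_\mu|\mu|\ge1$, it fails exactly when some valuation has $|x|<1$ and $|x^m\mu|<1$ for all $\mu$. This means that the vertex lies in the closure of $Z$ in $\operatorname{Spec}A_n$, that is, $Z$ meets $R_n$. ∎

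Write $z(-)$ for the good cycles of codimension $q$, with no modulus condition. By Lemma 1 there is an exact sequence
$$0\to C^q\to z(U\times P^\bullet)\to z(R_\bullet)\to Q\to0,\tag{2}$$
which defines $Q$. A cycle on $R_n$ vanishes in $Q$ if its closure in $U\times P^n$ is good.

## 3. The localization theorem

**Theorem 2.** The complex $Q$ is acyclic.

Fix $P=P^n$ and regard it as a product of simplices. Its barycentric coordinates $\lambda_i$, $i\in I$, fall into blocks, each with sum $1$. A simplex has one block, and a cube has the blocks $\{y_l,1-y_l\}$. Write $i\sim j$ for indices in the same block. For a face $F$, let $I(F)$ be the set of $i$ with $\lambda_i|_F\neq0$.

### Monomial cubes

A *monomial cube* is a map $\phi:\square^a\to\mathbb A^I$ such that each $\phi_i$ is either $0$ or a monic monomial in the coordinates $s_1,\dots,s_a$. It is *degenerate* if some $s_l$ does not occur. It is *$d$-fine* if the products $\phi^\alpha$, for $\alpha\in\{0,\dots,d\}^I$, are pairwise comparable under divisibility.

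Faces of $d$-fine cubes are $d$-fine. Let $\mathcal M_d(I)$ be their chain complex modulo degenerate cubes. Note that $\mathcal M_0(I)$ contains all monomial cubes.

**Lemma 3.** $\mathcal M_d(I)$ is a resolution of $\mathbb Z$.

*Proof.* Filter by the size of $J=\{i:\phi_i\ne0\}$. A nondegenerate cube with support $J$ is a tuple $(v_1,\dots,v_a)$ of nonzero vectors in $\mathbb N^J$, where $v_l$ lists the exponents of $s_l$. The face $s_l=0$ has smaller support, and the face $s_l=1$ deletes $v_l$.

Cut $\mathbb R^J_{\ge0}$ into rational cones by the hyperplanes $(\alpha-\alpha')^\perp$, for distinct $\alpha,\alpha'\in\{0,\dots,d\}^J$. The cube is $d$-fine exactly when all the $v_l$ lie in one closed cone. So the graded piece for $J$ is, up to shift, the augmented ordered chain complex of a simplicial complex. Its simplices are the finite subsets of $\mathbb N^J\setminus\{0\}$ lying in one cone.

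For $J\ne\emptyset$, this simplicial complex is covered by full simplices, one for each nonzero cone. The cover has the same nerve as the cover of the real simplex $\{\sum v_i=1\}$ by its convex intersections with the cones. By the nerve theorem the complex is contractible. The piece for $J=\emptyset$ is $\mathbb Z$ in degree $0$. ∎

A *cell* is a pair $(G,\phi)$ consisting of a face of $P$ and a monomial cube. It *lies in* a face $F$ if $G\subset F$ and $\phi_i=0$ for $i\notin I(F)$. It is *$d$-fine* if $\phi$ is $d$-fine and $\phi_i=1$ for all $i\in I(G)$.

Let $C_*(F)$ be the cellular chain complex of $F$. The cells lying in $F$ form the complex $\mathcal E(F)=C_*(F)\otimes\mathcal M_0(I(F))$, and the $d$-fine ones form a subcomplex $\mathcal E^{d}(F)$. Both resolve $\mathbb Z$. For the second, filter by $\dim G$: the graded pieces are shifts of $\mathcal M_d(I(F)\setminus I(G))$, so $\mathcal E^d(F)\to C_*(F)$ is a quasi-isomorphism.

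The acyclic carrier lemma now gives a chain map $\theta:C_*(P)\to\mathcal E^d(P)$ and a homotopy $h$ with
$$\theta(F)\in\mathcal E^d(F),\qquad h(F)\in\mathcal E(F),\qquad(\partial h+h\partial)(F)=\theta(F)-(F,0).\tag{3}$$

### General position

Given $N\ge1$ and $c\in k^I$, a cell defines a map $f:U\times G\times\square^a\to U\times P$ over $U$ by
$$f^*\lambda_i=\Big(1-x^N\sum_{j\sim i}c_j\phi_j(s)\Big)\lambda_i+x^Nc_i\phi_i(s).\tag{4}$$
If the cell lies in $F$, then $f$ factors through $U\times F$.

In the cubical case, a *piece* of $G\times\square^a$ is a face. In the simplicial case, it is the affine span of a simplex of the Eilenberg–Zilber triangulation. Each piece $T$ is identified with some $P^e$, and it projects onto a face of $G$ by a structure map.

**Lemma 4.** Fix $N$, a cell lying in $F$, and a good locally closed subset $Z\subset U\times F$. For general $c$, the set $f^{-1}(Z)$ meets $U\times T$ in codimension $\ge q$ for every piece $T$.

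*Proof.* It suffices to show that $\{(p,c):f(p)\in Z\}$ has codimension $\ge q$ in $U\times T\times\mathbb A^I$. Let $G'$ be the image of $T$ in $G$. For $J\subset I(F)$ define
$$\Psi_J:U\times G'\times\mathbb A^J\to U\times F,\qquad\Psi_J^*\lambda_i=\Big(1-\sum_{j\sim i}v_j\Big)\lambda_i+v_i,$$
where $v_j=0$ for $j\notin J$.

Stratify the source according to the blocks in which $\sum v_j=1$. In such a block, $\Psi_J$ is the projection $(\lambda,v)\mapsto v$. In any other block, it is the open immersion $(\lambda,v)\mapsto((1-\sum v_j)\lambda,v)$ into a larger simplex, followed by an affine-linear surjection onto a face. Thus each stratum maps smoothly to $U$ times a face. Hence $\Psi_J^{-1}(Z)$ has codimension $\ge q$.

Consider the open subset of $U\times T\times\mathbb A^I$ where $\phi_j(s)\ne0$ for all $j\in J$. It maps smoothly to $U\times G'\times\mathbb A^J$ by $v_j=x^Nc_j\phi_j(s)$. The preimages of the sets $\Psi_J^{-1}(Z)$ cover the set in question: at a given point, take $J=\{j:\phi_j(s)\ne0\}$. ∎

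**Lemma 5.** For each face $F$, let $Z_F\subset U\times F$ be closed of codimension $\ge q$, not necessarily good. There is a $d$ with the following property. Let $N$ be arbitrary, let $(G,\phi)$ be a $d$-fine cell, and let $F$ be the smallest face in which it lies. Then for general $c$, the closure of
$$f^{-1}(Z_F)\cap\{s_1\cdots s_a\ne0\}\tag{5}$$
meets $U\times T$ in codimension $\ge q$ for every piece $T$.

*Proof.* We may ignore empty $Z_F$. Put $r=1+\dim F-q$, so that $\dim Z_F\le r$. For every set of $r+1$ of the functions $x,\lambda_i$, choose a nonzero polynomial relation among them on $Z_F$. Let $d$ bound the degrees of all these relations, for all $F$.

Put $L=I(F)\setminus I(G)$, so that $\phi_i\ne0$ for $i\in L$. Obtain $L'$ from $I(G)$ by deleting one index in each block. Then $x,\lambda_L,\lambda_{L'}$ are coordinates on $U\times F$. In each chosen relation among these coordinates, substitute $\lambda_i=v_i\phi_i(s)$ for $i\in L$. The result has the form
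$$\sum_\alpha p_\alpha(x,\lambda_{L'})\,v^\alpha\,\phi(s)^\alpha .$$
By fineness, one of the $\phi^\alpha$ that occur divides all the others. Divide by it. For *every* value of $s$, the quotient is a nonzero polynomial in the corresponding $r+1$ variables among $x,v_L,\lambda_{L'}$.

Let $W\subset U\times\mathbb A^L\times\mathbb A^{L'}\times\square^a$ be the common zero set of these quotients. On each fibre of $W\to\square^a$, any $r+1$ coordinates are algebraically dependent. So every fibre has codimension $\ge q$.

Pull $W$ back to a closed set $W'\subset U\times G\times\square^a\times\mathbb A^I$, by substituting $x^Nc_i$ for $v_i$ ($i\in L$) and (4) for $\lambda_i$ ($i\in L'$). For fixed $(x,\lambda,s)$, this substitution is an affine-linear surjection $\mathbb A^I\to\mathbb A^L\times\mathbb A^{L'}$. Indeed, for $j\in I(G)$ we have $\phi_j=1$. Varying $c_j$ therefore moves $f$, within the block of $j$, in the direction from $\lambda$ to the $j$-th vertex, and these directions span the tangent space of $G$.

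It follows that $W'$ has codimension $\ge q$ in every fibre over $G\times\square^a$, and hence in each $U\times T\times\mathbb A^I$. Its fibre over a general $c$ is closed, contains (5), and meets each $U\times T$ in codimension $\ge q$. ∎

### Proof of Theorem 2

Represent a class in $H_n(Q)$ by $Z\in z(R_n)$ whose restriction to each proper face $F$ extends to a good cycle on $U\times F$. Extend $Z$ to a good cycle on an open neighbourhood of $R_n$. Let $Z_F$ be the closure of $\operatorname{Supp}Z\cap(U\times F)$.

Choose $d$ by Lemma 5, and then $\theta$ and $h$ as in (3). Only finitely many cells, together with their faces, are involved.

Next choose $N$. On each piece $T=P^e$, the map (4) is congruent modulo $x^N$ to a structure map. Its degree in the coordinates of $T$ is bounded independently of $N$ and $c$. So for large $N$, every $f^*(x^m\mu)$ lies in the positive weight part of $A_e$. Hence $f$ maps $R_e$ into $R_n$.

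Finally choose $c$ general. For each of our cells put
$$\langle G,\phi\rangle=\sum_T\pm(f|_T)^*Z,$$
where $T$ runs over the top-dimensional pieces, with their orientation signs. By Lemma 4 this defines a chain map to $z(R_\bullet)$ modulo degenerate cycles. It has three properties.

- We have $\langle P,0\rangle=Z$.
- A cell lying in a proper face $F$ maps to $0$ in $Q$. To see this, apply Lemma 4 to the good extension of $Z|_F$.
- A $d$-fine cell maps to $0$ in $Q$. By Lemma 4, $f^{-1}(\operatorname{Supp}Z)\cap\{s_l=0\}$ has codimension $\ge q+1$, so no component of $f^*Z$ lies in $s_l=0$. Lemma 5 then shows that the closure of $f^*Z$ is good.

By (3), $Z=-\partial\langle h(P)\rangle$ in $Q$. ∎

### Passage to motivic cohomology

**Corollary 6.** There is a $k^\times$-equivariant equivalence
$$C^q\simeq\big|\operatorname{cofib}\big(\mathbb Z(q)(U)\to\mathbb Z(q)(R_\bullet)\big)\big|\,[2q-1].$$

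*Proof.* Let $z(n,r)$ be the group of codimension $q$ cycles on $R_n\times\Delta^r$ that meet all products of faces properly. By purity, this is the complex $\mathbb Z(q)[2q]$ of $R_n\times\Delta^r$ with supports in the good closed subsets. Forgetting supports gives a map
$$|z(n,\bullet)|\to\mathbb Z(q)(R_n)[2q],$$
natural in $n$. It is an equivalence, by two standard theorems and passage to the limit over affine neighbourhoods of $R_n$:

- On a smooth affine scheme, requiring proper intersection with finitely many given closed subsets does not change the homology of Bloch's complex [L2, Part I, II.3.5].
- Bloch's complex computes motivic cohomology [MVW, Lecture 19], [L3].

Next we show that pull-back $z(\bullet,0)\to z(\bullet,r)$ is a quasi-isomorphism. Restriction to a vertex is a left inverse. For surjectivity on homology, pull a cycle $Z\in z(n,r)$ back along
$$(p,t,v)\mapsto(p,(1-t)v+tc),\qquad t\in\square^1,$$
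with $c\in\Delta^r(k)$ general, and cut $P^n\times\square^1$ into pieces.

Let $T$ be a piece over a face $F$, and let $F'$ be a face of $\Delta^r$. Where $t\ne0$, letting $c$ vary gives a smooth map to $U\times F\times\Delta^r$. So for general $c$ the preimage of $Z$ has codimension $\ge q$ there. Where $t=0$, the preimage is contained in the preimage of $Z$ under the flat projection $T\times F'\to F\times F'$. We thus obtain a homology from $Z$ to the pull-back of $Z|_{v=c}$.

Hence $z(R_\bullet)\simeq|\mathbb Z(q)(R_\bullet)|[2q]$. The same argument gives a compatible equivalence $z(U\times P^\bullet)\simeq\mathbb Z(q)(U)[2q]$. Now use (2) and Theorem 2. ∎

## 4. K-theory of the local rings

We use the following known results. Differential forms, $HH$ and $HC$ are taken over $\mathbb Q$.

**(K1)** On quasi-compact quasi-separated $k$-schemes there is a natural Adams decomposition $K_{\mathbb Q}\simeq\bigoplus_q\mathbb Q(q)[2q]$. On essentially smooth schemes, $\mathbb Q(q)$ is classical motivic cohomology [EM, Theorem 1.1], [Bo, Theorem 4.1].

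**(K2)** For an Artinian local $k$-algebra $D$ with residue field $k$, there is a natural equivalence $\widetilde{\mathbb Q}(q)(D)\simeq\widetilde{L\Omega}{}^{<q}_D[-1]$. This is the graded form of Goodwillie's theorem, and a special case of the fundamental fibre sequence of [EM, §4].

**(K3)** On schemes essentially of finite type over $k$, we have $\operatorname{fib}(K\to KH)\simeq\operatorname{fib}(HC\to L_{\rm cdh}HC)[1]$ [CHW, §1].

Let $(B_\bullet,\mathfrak j_\bullet)$ be one of the following:

- the simplicial or cubical ring $A_\bullet$, with its ideal of weights $\ge m$, so that $B/\mathfrak j=k_m$;
- the simplicial ring $\bar A_\bullet=A_\bullet/(x)$, with its ideal of weights $\ge2m$.

In each case $\mathfrak j_\bullet$ is acyclic. For cubes, $a\mapsto y_{n+1}a$ is a contraction, up to sign. For simplices, the weight $w\ge m$ part of $A_n$ consists of the forms of degree $\lfloor w/m\rfloor\geq 1$ in $y_0,\dots,y_n$. Such a form with vanishing faces is divisible by $y_0\cdots y_n$, so it is the only nonzero face of the same form on $\Delta^{n+1}$. Finally, the weight $w$ part of $\bar A$ is the quotient of the weight $w$ part of $A$ by $x$ times its weight $w-1$ part.

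Write $B^{\rm loc}$ for the termwise localization at the vertex.

**Lemma 7.**

(a) For any $B_\bullet$-module $M_\bullet$, the map $M\to M\otimes_BB^{\rm loc}$ is a quasi-isomorphism.

(b) The map $|K_{\ge0}(B^{\rm loc}_\bullet)|\to|K_{\ge0}(B_\bullet/\mathfrak j_\bullet)|$ is an equivalence.

*Proof.* (a) The face maps of $B$ are surjective. The normalized complex therefore shows that $H_n(M)$ is a $B_n$-module and that $H_n(M\otimes_BB^{\rm loc})$ is its localization at the vertex.

Any $a\in\mathfrak j_n$ is homotopic to $0$ in $\mathfrak j$ over $P^n\times P^1$. For cubes use $y_{n+1}a$, and for simplices use that $\mathfrak j$ is a contractible Kan complex. Multiplying this homotopy by an element of $M_n$ with vanishing faces shows that $a$ kills $H_n(M)$. Since $B_n/\mathfrak j_n$ is local, localization does not change $H_n(M)$.

(b) By (a), $B^{\rm loc}\to B/\mathfrak j$ is a weak equivalence. For a local $k$-algebra $k\oplus\mathfrak n$ there is a natural bijection $GL_r(k\oplus\mathfrak n)=GL_r(k)\times\mathfrak n^{r^2}$. So we get weak equivalences on $|GL|$ and on $|BGL|$. The map on $|BGL^+|$ is then a homology equivalence of connected infinite loop spaces, hence an equivalence. Finally, $K_0=\mathbb Z$ for all these rings. ∎

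Part (b) is the classical argument for the K-theory of simplicial rings, going back to Waldhausen.

## 5. Proof of Theorem B

In this section $B$ is the simplicial ring $A$ or $\bar A$. Each $B_n$ is a polynomial ring, because
$$A_n=k[x,u_0,\dots,u_n]\big/\big(\textstyle\sum u_i-x^m\big),\qquad u_i=x^my_i.$$
We first deal with torsion, by a variant of Suslin's rigidity argument.

**Lemma 8.** The homology groups of $|\widetilde{\mathbb Z}(q)(B_\bullet^{\rm loc})|$ are $\mathbb Q$-vector spaces.

*Proof.* Let $\ell$ be a prime and $\mathcal H=H^i(-,\mathbb Z/\ell(q))$. This is a homotopy invariant presheaf with transfers, and it vanishes on smooth local schemes for $i>q$. By the spectral sequence of a realization, it suffices to show that $\widetilde{\mathcal H}(B^{\rm loc}_\bullet)$ is acyclic.

Let $\xi\in\widetilde{\mathcal H}(B_n^{\rm loc})$ have vanishing faces. Represent it on an open set $\{g\ne0\}\subset\operatorname{Spec}B_n$ on which its faces still vanish. Write $g=1+g_1+\dots+g_e$, with $g_l$ of weight $l$.

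Put $S=\operatorname{Spec}B_n^{\rm loc}$. The grading defines an action $(a,p)\mapsto a\cdot p$ of the monoid $\mathbb A^1$, which preserves faces. Pull $\xi$ back along this action to a class $\xi'$ on
$$Y=\{(a,p)\in\mathbb A^1\times S:\ g(a\cdot p)\ne0\}.$$
With $b=1/a$, the complement of $Y$ in $\mathbb P^1_S$ is the spectrum of the finite free algebra
$$D=B_n^{\rm loc}[b]\big/\big(b\,(b^e+g_1b^{e-1}+\dots+g_e)\big).$$

Lift a unit of $D$ to a rational function on $\mathbb P^1_S$ that is regular near $\operatorname{Spec}D$. Its divisor is a finite correspondence from $S$ to $Y$. By linear interpolation, it is independent of the lift up to $\mathbb A^1$-homotopy (compare [MVW, Lecture 7]). Evaluating $\xi'$ on it defines a homomorphism $\chi:D^\times\to\mathcal H(S)$, compatible with base change. We have
$$\chi(1-b)=\xi'|_{a=1}-\xi'|_{a=0}=\xi.$$

Since $b$ is nilpotent modulo $\mathfrak j_nD$, we can write $1-b=\gamma^\ell(1+\sum h_lb^l)$ with $\gamma\in D^\times$ and $h_l\in\mathfrak j_n^{\rm loc}$. Thus $\xi=\chi(1+\sum h_lb^l)$.

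By Lemma 7(a), $\mathfrak j^{\rm loc}$ is a contractible Kan complex. Choose homotopies $\tilde h_l:\Delta[n]\times\Delta[1]\to\mathfrak j^{\rm loc}$ from $h_l$ to $0$. Over each simplex $\sigma$ of the prism, apply the base change of $\chi$ to the unit $1+\sum\tilde h_l(\sigma)b^l$. This gives a homotopy from $\xi$ to $0$ in $\mathcal H(B^{\rm loc}_\bullet)$. It vanishes on $\partial\Delta[n]\times\Delta[1]$, because $\xi'$ vanishes over the faces. So the class of $\xi$ is zero. ∎

Lemmas 7(b) and 8, together with (K1) and (K2), give
$$|\widetilde{\mathbb Z}(q)(B^{\rm loc})|\simeq|\widetilde{\mathbb Q}(q)(B/\mathfrak j)|\simeq|\widetilde{L\Omega}{}^{<q}_{B/\mathfrak j}|[-1]\simeq|\widetilde\Omega^{<q}_B|[-1].\tag{6}$$
The last step holds because derived forms commute with realization.

Let $\iota$ be contraction with the Euler derivation of the grading, and put $\Phi^p(B)=\ker(\iota|_{\widetilde\Omega^p_B})$. In weight $w>0$ we have $d\iota+\iota d=w$. Hence
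$$\widetilde\Omega_B^p\cong\Phi^p(B)\oplus\Phi^{p-1}(B),\qquad\widetilde\Omega_B^{<q}\simeq\Phi^{q-1}(B)[1-q].\tag{7}$$
Write $B=k\otimes B^0$, with $B^0$ the corresponding ring over $\mathbb Q$. Then $\Phi^p(B)=\bigoplus_i\Omega_k^{p-i}\otimes_{\mathbb Q}\Phi^i(B^0)$.

A form $\omega$ of weight $w$ satisfies $\alpha*\omega=\alpha^w(\omega+d\log\alpha\wedge\iota\omega)$. So $\alpha$ acts on the weight $w$ part of $\Phi^p$ by $\alpha^w$.

The ring $A^0_\bullet$ is a $\mathbb Q[x]$-flat resolution of $\mathbb Q_m=\mathbb Q[x]/(x^m)$. We may therefore compute with the Koszul algebra $\mathbb Q[x,\varepsilon]$, where $\varepsilon$ has degree $1$, weight $m$ and boundary $x^m$. For $p\ge1$, the complex $|\Omega^p_{A^0}|$ is equivalent to
$$\mathbb Q_m\,(d\varepsilon)^p\xrightarrow{\ pm\,x^{m-1}\ }\mathbb Q_m\,dx\,(d\varepsilon)^{p-1},$$
in degrees $p$ and $p-1$. By (7) and induction on $p$, the homology of $\Phi^p(A^0)$ lies in degree $p$. It consists of one copy of $\mathbb Q$ in each weight $pm<w<(p+1)m$.

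Similarly $\bar A^0$ is modelled by $\mathbb Q[\varepsilon]$, whose $p$-forms have basis $(d\varepsilon)^p$ and $\varepsilon(d\varepsilon)^p$. So the homology of $\Phi^p(\bar A^0)$ is a single copy of $\mathbb Q$, in degree $p+1$ and weight $(p+1)m$.

Consequently
$$H_j\Phi^{q-1}(A)=\bigoplus_{jm<w<(j+1)m}\Omega_k^{q-1-j}\{w\},\qquad H_j\Phi^{q-2}(\bar A)=\begin{cases}\Omega_k^{q-1-j}\{jm\},&j\ge1,\\0,&j=0.\end{cases}$$
With $j=n+1-q$, so that $q-1-j=n-2j$, the equivalence (6) for $B=A$ gives the known formula
$$K_{n+1}(k_m,(x))^{(q)}\cong H_j\Phi^{q-1}(A)=\bigoplus_{jm<w<(j+1)m}\Omega_k^{n-2j}\{w\}.\tag{8}$$

Each $A_n$ is smooth over $k[x]$, so the Gysin triangles for $x=0$ are natural in $n$:
$$\mathbb Z(q)(\mathcal O_n)\to\mathbb Z(q)(R_n)\to\mathbb Z(q-1)(\mathcal O_n/x)[-1].$$
Divide by the Gysin triangle of $0\in\mathbb A^1$ and realize. Corollary 6, (6) and (7) then give an equivariant triangle
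$$|\Phi^{q-1}(A)|[q-1]\to C^q\to|\Phi^{q-2}(\bar A)|[q-1].$$
The weights in the homology of the first term are not divisible by $m$, while those of the third term are. The operator $2*$ separates them. So the connecting maps vanish and the homology sequences split equivariantly. This proves Theorem B. ∎

## 6. Proof of Theorem A

Now $A_\bullet$ is cubical, and $\operatorname{Spec}A_n$ is a normal toric variety, singular in general. We use three more known facts.

**(K4)** $CH^q_\square(m,n)$ is a module over the big Witt ring $\mathbb W_{m-1}(k)\cong k^{m-1}$, and the Teichmüller element $[\alpha]$ acts as $\alpha*$ [KP2, Theorems 1.2 and 1.3]. Thus it is a sum of $k$-vector spaces of weights $1,\dots,m-1$.

**(K5)** $KH_{\mathbb Q}$ satisfies h-descent. In particular $KH(Y/\Gamma)_{\mathbb Q}\simeq KH(Y)_{\mathbb Q}^\Gamma$ for a finite group $\Gamma$ acting on an affine $k$-variety $Y$ [Ci], [CD, §§3.3 and 14.3].

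**(K6)** On a normal affine toric variety, $H^i_{\rm cdh}(\Omega^p_{/k})=0$ for $i>0$, and $H^0_{\rm cdh}(\Omega^p_{/k})=\bigoplus_\chi\chi\cdot\bigwedge^pV_\chi$. Here $\chi$ runs over the monomials, and $V_\chi$ is the $k$-span of the smallest face of the monomial cone containing $\chi$ [CHWW, §3 and Theorem 4.1].

By (K4) and a transfer argument, we may assume that $k$ contains a primitive $m$-th root of unity $\zeta$. Let $\Sigma\subset\mathbb Q[k^\times]$ be the multiplicative set generated by
$$[\zeta]-1\qquad\text{and}\qquad[2]-2^w\quad(w\ge m).$$
By (K4), $\Sigma$ acts invertibly on $CH^q_\square(m,n)$. Call a module *negligible* if it vanishes after inverting $\Sigma$. All spectra in this section are rationalized.

**Step 1.** *The spectrum $KH(\mathcal O_n)$ is connective. The fibre of $\widetilde{KH}(\mathcal O_n)\to K(R_n)/K(U)$ is connective and has negligible homotopy groups.*

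Put $y_i=\eta_i^m$. Let $X'$ be the spectrum of the ring generated by $x$ times the squarefree monomials in $\eta_1,\dots,\eta_n$. This is the affine cone over the Segre embedding of $(\mathbb P^1)^n$, so it is smooth away from its vertex. The group $\Gamma=\mu_m^n$ scales the $\eta_i$, and $X'/\Gamma=\operatorname{Spec}A_n$.

Homotopy invariance gives $KH(X')=K(k)$ and $K(X'[1/x])=K(U)$. Let $W$ run over the closed subsets of $X'$ that miss the vertex and are stable under $\Gamma$ and $\zeta$. They lie in the smooth locus, so $KH$ with supports in $W$ is the K-theory $K'(W)$ of coherent sheaves. Localization and (K5) give
$$\widetilde{KH}(\mathcal O_n)\simeq\operatorname{colim}_WK'(W)^\Gamma[1],\qquad K(R_n)/K(U)\simeq\operatorname{colim}_WK'(W[1/x])^\Gamma[1].$$
The fibre is therefore $\operatorname{colim}_WK'(W\cap\{x=0\})^\Gamma[1]$. This proves both connectivity statements.

Away from the vertex, $\{x=0\}$ is the union of the cones $D_i$ over the divisors $\eta_i=\infty$. The automorphism $x\mapsto\zeta x$, $\eta_i\mapsto\zeta^{-1}\eta_i$ is the identity on $D_i$. So on each stratum $W\cap D_i\setminus\bigcup_{l<i}D_l$, the element $\zeta$ acts as an element of $\Gamma$. By the localization sequences, a power of $[\zeta]-1$ kills the homotopy groups of the fibre.

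**Step 2.** *The spectrum $K(\mathcal O_n)$ is connective, and the fibre of $|K(\mathcal O_\bullet)|\to|KH(\mathcal O_\bullet)|$ has negligible homotopy groups.*

Let $\mathcal F_{HH}$ and $\mathcal F_{HC}$ be the fibres of the maps from $HH$ and $HC$ to their cdh sheafifications. By [CHW, §2],
$$\pi_iL_{\rm cdh}HH=\bigoplus_pH_{\rm cdh}^{p-i}(\Omega^p).$$
Like the groups $HH_i$, these are modules over the coordinate ring and commute with localization. For $A_n$ they are given by (K6) and the Künneth formula for $k/\mathbb Q$. In particular $\pi_i\mathcal F_{HH}(A_n)=0$ for $i<-1$.

The only monomials of $A_n$ of weight $<m$ are the powers of $x$, and they lie on an extremal ray of the monomial cone. So the inclusion $k[x]\subset A_n$ induces isomorphisms in weights $<m$ on both $HH$ and $L_{\rm cdh}HH$. Since $\mathcal F_{HH}(k[x])=0$, the modules $\pi_i\mathcal F_{HH}(A_n)$ have only weights $\ge m$. They are therefore negligible.

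Apply Lemma 7(a) to the $A_\bullet$-modules $\pi_i\mathcal F_{HH}(A_\bullet)$. It shows that $|\mathcal F_{HH}(\mathcal O_\bullet)|\simeq|\mathcal F_{HH}(A_\bullet)|$, which has negligible homotopy groups.

Each $\mathcal F_{HC}(\mathcal O_n)$ is bounded below, since the cdh cohomological dimension is finite. Use Connes' triangle $\mathcal F_{HH}\to\mathcal F_{HC}\to\mathcal F_{HC}[2]$ and induct on the degree. We find that each $\mathcal F_{HC}(\mathcal O_n)$ lies in degrees $\ge-1$, and that $|\mathcal F_{HC}(\mathcal O_\bullet)|$ has negligible homotopy groups. Step 2 now follows from (K3) and Step 1.

**Step 3.** By Lemma 7(b) and the connectivity in Step 2, we have maps
$$\widetilde K(k_m)\xleftarrow{\ \simeq\ }|\widetilde K(\mathcal O_\bullet)|\longrightarrow|K(R_\bullet)/K(U)|.$$
By Steps 1 and 2, the second map is an isomorphism on homotopy groups after inverting $\Sigma$. Both maps respect the decomposition (K1). Corollary 6 therefore gives
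$$CH^q_\square(m,n)\cong\Sigma^{-1}K_{n+1}(k_m,(x))^{(q)}.$$
If $q\le n$, all the weights in (8) exceed $m$, so the right side is zero. If $q>n+1$, there are no cycles. This proves Theorem A. ∎

For $q=n+1$, the same formula gives $(\Omega^n_k)^{m-1}$, in agreement with Rülling's theorem.

## 7. Proof of Theorem C

### Park's hypothesis

Park's cubical coordinates are $t_i=1-1/y_i$, with faces $t_i\in\{0,\infty\}$. His modulus condition on a curve requires that, at each place over $x=0$, some $1-t_i$ is divisible by $x^2$. When $i=1$, the place contributes
$$\operatorname{res}\big(x^{-3}(1-t_1)\,d\log t_2\big)$$
to $R_2$. When $i=2$, one exchanges the indices and changes the sign.

The map $\psi(x)=x+x^2$ is finite and flat, fixes $0$, and is étale at $0$. So $\psi^*$ is an endomorphism of both the sup complex and the strong sup complex.

The curve $Z:(t_1,t_2)=(1-x^2,x^2)$ is admissible for both conditions and meets no face. We have
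$$R_2(Z)=\operatorname{res}_0\frac{d(x^2)}{x^3}=0,\qquad R_2(\psi^*Z)=\operatorname{res}_0\frac{d(\psi^2)}{x^3}=6.$$
If $R_2$ induced an injection on homology, then $Z$ would be a boundary. Then $\psi^*Z$ would be a boundary too, contradicting $R_2(\psi^*Z)\neq 0$. This proves part 1.

### Regulators

Let $Y_0,\dots,Y_n$ be homogeneous coordinates on $\mathbb P^n$, and put $\sigma=\sum Y_l$. Let $\mathcal I$ be the ideal sheaf of $H=\{\sigma=0\}$. Let $\Pi$ be the normal crossing divisor $\sigma Y_0\cdots Y_n=0$. With $E$ the Euler vector field, define rational forms on $\mathbb P^n$ by
$$\omega_i=\sigma\,\iota_E\,\iota_{\partial/\partial Y_i}\,\Xi,\qquad\Xi=d\log Y_0\wedge\dots\wedge d\log Y_n.$$
For example, when $n=2$ we have $\omega_0=y_0^{-1}d\log(y_2/y_1)$ and $\omega_2=y_2^{-1}d\log(y_1/y_0)$. These forms have three properties.

(a) On $Y_i\ne0$, the form $\omega_i$ lies in $\mathcal I\,\Omega^{n-1}(\log\Pi)$.

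(b) On $Y_iY_j\ne0$, the difference $\omega_i-\omega_j$ lies in $\mathcal I^2\,\Omega^{n-1}(\log\Pi)$.

(c) For $l\ne i$, the residue of $\omega_i$ along $Y_l=0$ is $(-1)^l$ times the corresponding form on that face.

Properties (a) and (c) follow directly from the formula. For (b), note that $\Xi$ is $\sigma$ times a logarithmic form, and that $E$ and $\partial/\partial Y_i-\partial/\partial Y_j$ are logarithmic vector fields on $Y_iY_j\neq0$.

For an admissible curve $C\subset U\times\Delta^2$ and $m\le w<2m$, put
$$\rho_w(C)=\sum_{x(p)=0}\operatorname{Tr}_{k(p)/k}\operatorname{res}_p\big(x^{-w}\omega_i\big).$$
Here $p$ runs over the places of $C$, and $i$ is any index with $Y_i(p)\ne0$. By (b) and the modulus condition, the choice of $i$ does not matter. Clearly $\rho_w(\alpha*C)=\alpha^w\rho_w(C)$.

**Lemma 9.** The map $\rho_w$ vanishes on boundaries.

*Proof.* As in [P1], we use reciprocity on a surface. We may assume $k=\bar k$. Let $W\subset U\times\Delta^3$ be an admissible surface. We may assume that $x$ is nonconstant on $W$.

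Choose a smooth projective model $S\to\mathbb P^1\times\mathbb P^3$ of $W$ on which the preimage of $\{x=0\}\cup\Pi$ has simple normal crossings. Call a component of this preimage *vertical* if it lies in $x=0$. For each point $p\in S$ with $x(p)=0$, choose $i$ with $Y_i(p)\ne0$ and put $\eta_p=x^{-w}\omega_i$.

The modulus condition gives $\mathcal I\mathcal O_S\subset x^m\mathcal O_S$ near $x=0$. By (b), the forms $\eta_p$ attached to the points of one vertical curve differ by forms that are regular at its generic point. So their Parshin residues along that curve sum to zero. At each point $p$, the residues of $\eta_p$ along all curves through $p$ also sum to zero. Therefore
$$\sum_{D\text{ not vertical}}\ \sum_{p\in D,\ x(p)=0}\operatorname{res}_p\operatorname{Res}_D\eta_p=0.$$

If $D$ maps into $H$, its residue vanishes by (a). Any other $D$ that occurs dominates a component $D'$ of $W\cap\{y_l=0\}$. The index $l$ is unique because $W$ is good. By (c), this $D$ contributes
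$$(-1)^l\operatorname{ord}_D(y_l)\,[k(D):k(D')]\,\rho_w(D').$$
The total is $\rho_w(\partial W)$. ∎

For $0\ne g=\sum g_wx^w\in x^mk[x]$, the curve $L_g:y=(1/g,-1/g,1)$ is admissible and meets no face. On it $\omega_0=dg$, so $\rho_w(L_g)=wg_w$. Hence
$$(\rho_w)_w:CH^2_\Delta(m,2)\to\bigoplus_{m\le w<2m}k\{w\}$$
is surjective. By Theorem B, the source is isomorphic to the target. An equivariant additive map between them preserves weights. It is also $k$-linear, because the $w$-th powers span $k$ over $\mathbb Q$. So this surjection is an isomorphism.

From now on $m=2$. Let $C$ be one of Park's curves in $U\times\square^2$, not contained in the diagonal. Its triangulation is $\tau C=C'-C''$, where $C'$ and $C''$ are the images of $C$ under
$$(y_1,\ y_2-y_1,\ 1-y_2)\qquad\text{and}\qquad(y_2,\ y_1-y_2,\ 1-y_1).$$
Both curves are admissible. Identify $\Delta^1$ with Park's $\square^1$ by $t=-y_1/y_0$. Then $\partial\tau C=\partial C$.

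Consider a place over $x=0$ with $|y_1|\ge|y_2|$. Use $\omega_0$ on $C'$ and $\omega_2$ on $C''$. Modulo $y_1^{-2}$ times logarithmic forms, their difference is
$$\frac1{y_1}\Big(d\log\frac{1-y_2}{y_2-y_1}+d\log\frac{y_1-y_2}{y_2}\Big)=(1-t_1)\,d\log t_2.\tag{9}$$
The case $|y_2|\ge|y_1|$ follows by antisymmetry. So $\rho_3(\tau C)=R_2(C)$, which completes the proof of part 2.

### The four-term sequence

Let $[a,b]$ be the point $x=1/a$, $t=b$ of $U\times\Delta^1$, interpreted as $0$ if $a=0$ or $b=1$. Let $\mathcal N$ be the group generated by the triangulations of Park's bilinearity curves
$$\Big(x,\ \frac{(1-ax)(1-a'x)}{1-(a+a')x},\ b\Big),\qquad\Big(\frac1a,\ t,\ \frac{b(t-b')}{t-bb'}\Big).$$
These are written in the coordinates $(x,t_1,t_2)$, with $a,a'\ne0$ and $b,b'\ne0,1$. Their boundaries are
$$[a+a',b]-[a,b]-[a',b]\qquad\text{and}\qquad[a,b]+[a,b']-[a,bb'].$$
So the free abelian group on the $k$-rational points, modulo $\partial\mathcal N$, is $k\otimes k^\times$. Both $\rho_2$ and $\rho_3$ vanish on $\mathcal N$. For the first family this follows from (9), and for the second $x$ is constant.

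Define
$$\mathcal T(k)=\frac{\{C\in C^2_2:\ \partial C\text{ is supported on }k\text{-rational points}\}}{\partial C^2_3+\mathcal N}.$$
For $k=\bar k$, this is Park's definition with simplices in place of cubes. The boundary map induces $\delta:\mathcal T(k)\to k\otimes k^\times$. By construction, the sequence
$$CH^2_\Delta(2,2)\to\mathcal T(k)\xrightarrow{\delta}k\otimes k^\times\to CH^2_\Delta(2,1)$$
is exact. By part 2, the first map is injective and is split by $(\rho_2,\rho_3)$.

Now consider the conic $C_a$. Its coordinates sum to $1$, and it has modulus $2$. It misses $y_0=0$, and it is tangent to the other two sides at $x=1/a$ and $x=1$. Thus
$$\partial C_a=-2[a,(a-1)/a]+2[1,1-a].$$
On $C_a$ we have
$$\omega_0=2ax^2\,d\log\frac{1-x}{1-ax}=\big(-2a(1-a)x^2+O(x^3)\big)\,dx.$$
Put $e(u)=u\otimes u$. Since $k\otimes(-1)=0$, we obtain
$$\rho_2(C_a)=0,\qquad\rho_3(C_a)=-2a(1-a),\qquad\delta(C_a)=2\big(e(a)+e(1-a)\big).\tag{10}$$

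Cathelineau's theorem [Ca, Proposition 6] states that
$$0\to\beta(k)\to k\otimes k^\times\to\Omega^1_k\to0$$
is exact, where $\langle a\rangle\mapsto e(a)+e(1-a)$ and $a\otimes b\mapsto a\,d\log b$. So (10) shows that $\operatorname{im}\delta\supset\beta(k)$.

For the reverse inclusion, apply the residue theorem to the absolute $2$-form $x^{-1}\iota_E\Xi$ on an admissible curve in $U\times\Delta^2$. The form $\iota_E\Xi$ lies in $\mathcal I\,\Omega^2(\log\Pi)$. So by the modulus condition there are no residues over $H$, and there are none at $x=\infty$. The remaining residues show that $(x,t)\mapsto\operatorname{Tr}(x^{-1}d\log t)$ defines a map
$$\kappa:CH^2_\Delta(2,1)\to\Omega^1_k.$$
Since $\kappa[a,b]=a\,d\log b$, it follows that $\operatorname{im}\delta=\beta(k)$ and that $\kappa$ is surjective.

If $k=\bar k$, every point is rational, so $\kappa$ is also injective. For general $k$, the group $CH^2_\Delta(2,1)$ is torsion-free by Theorem B. By transfers it injects into the corresponding group over $\bar k$, so $\kappa$ is again injective.

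We have now proved the exactness of the four-term sequence and the isomorphism
$$(\rho_2,\rho_3,\delta):\mathcal T(k)\xrightarrow{\ \sim\ }k\{2\}\oplus k\{3\}\oplus\beta(k)\{1\}.\tag{11}$$
The part of odd weight is the sequence (1).

By (10), the submodule generated by the $C_a$ lies in the odd part and surjects onto $\beta(k)$. It contains $2*C_a-2C_a$, whose image under (11) is $(0,-12a(1-a),0)$. Cubes generate $k$ additively, since $(\alpha+1)^3-2\alpha^3+(\alpha-1)^3=6\alpha$. So this submodule is the whole odd part.

It remains to check the four-term relation on the three components of (11). For $\rho_2$ it is trivial. For $\rho_3$ it is the identity
$$a(1-a)-b(1-b)+ab(a-b)+(1-a)(1-b)(b-a)=0.$$
For $\delta$, use $\alpha\big(e(c)+e(1-c)\big)=e(\alpha c)+e(\alpha-\alpha c)-e(\alpha)$. The sum then reduces to $2\big(e(a-b)+e(b-a)\big)=0$. This proves Theorem C. ∎
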